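# The Round Complexity of Quantum Weak Coin Flipping via Positive Semidefinite Supermartingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many quantum messages two distrustful parties need in order to flip a coin when they want opposite outcomes. For bias $\varepsilon$ the answer is $\exp\big((\pi^2/\sqrt8+o(1))/\sqrt\varepsilon\big)$. The best earlier bounds known to us are $\exp(\Omega(1/\sqrt\varepsilon))$ from below and $(1/\varepsilon)^{O(1/\varepsilon)}$ from above.

Security is certified by a positive semidefinite supermartingale in the form of a two-sided matrix product. Because it decreases in the Loewner order, its drift is described by a nonnegative analytic function. Both bounds reduce to the question of how sharply such a function can concentrate.

## 1 Introduction

In a *weak coin flipping* protocol, Alice and Bob start unentangled, exchange quantum messages, and each name a winner. If both are honest, they agree and each wins with probability $1/2$. The protocol has *bias at most* $\varepsilon$ if, against every strategy of a dishonest party,

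$$\mathbb P(\text{the honest party concedes})\le \tfrac12+\varepsilon .$$

Classically, one of the two parties can always force a win. Mochon (2007) showed that quantum protocols achieve every $\varepsilon>0$, and the cost of doing so has remained open. Let $n(\varepsilon)$ be the least number of messages in a protocol with bias at most $\varepsilon$, with no limit on the size of its finite-dimensional registers. We prove that

$$\lim_{\varepsilon\downarrow0}\ \sqrt\varepsilon\,\log n(\varepsilon)=\frac{\pi^2}{\sqrt8}.\tag{1}$$

Our argument resembles the work of Wang and Ramdas (2024) in that a matrix process is controlled in the Loewner order before any scalar is extracted from it. They build positive semidefinite (PSD) supermartingales by multiplying from both sides, and they transform them with operator monotone maps. Similar operations appear when we prove security and when we measure the work that a protocol must do. In coin flipping, Loewner-monotone certificates go back to Kitaev and Mochon, whose formalism we use throughout.

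The paper makes three contributions.

1. We turn nonnegative kernels into coin flipping certificates (Lemma 4.1). The bias is governed by the variance of the kernel, and the number of messages by its size in a complex strip.
2. We obtain the upper bound in (1), with registers of only $O(\log(1/\varepsilon))$ qubits (Theorem 4.6).
3. We find symmetric potentials that control the drift of every protocol (Lemma 5.1). They give the lower bound in (1), including its constant (Theorem 5.2).

Section 2 collects the background. Section 3 converts certificates into protocols, and Sections 4 and 5 prove the two halves of (1). Section 6 contains remarks, and Section 7 proves two deferred lemmas.

## 2 Preliminaries and Related Work

### 2.1 Matrix and Complex Analysis

Bold capitals denote complex matrices, and $\preceq$ is the Loewner order. An adapted sequence of PSD matrices $\{\mathbf Y_k\}$ is a *PSD supermartingale* if $\mathbb E(\mathbf Y_k\mid\mathcal F_{k-1})\preceq\mathbf Y_{k-1}$. The letter $C$ denotes constants that may change between lines and are absolute unless stated otherwise.

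The following is the finite-dimensional case of the exact Calderón property of Hilbert couples (Ameur, 2003).

**Fact 1 (Simultaneous Contraction).** Let $\mathbf D$ be positive definite, and let $u,w$ be vectors such that
$$\langle u,\mathbf D(\mathbf D+\lambda\mathbf I)^{-1}u\rangle\le\langle w,\mathbf D(\mathbf D+\lambda\mathbf I)^{-1}w\rangle\quad\text{for all }\lambda>0.$$
Then some matrix $\mathbf T$ satisfies $\mathbf Tw=u$, $\ \mathbf T^*\mathbf T\preceq\mathbf I$ and $\mathbf T^*\mathbf D\mathbf T\preceq\mathbf D$.

We also need a standard quadrature bound (Trefethen and Weideman, 2014, Theorem 5.1).

**Fact 2 (Trapezoidal Rule).** Let $F$ be analytic on the strip $|\operatorname{Im}z|<\sigma$ and tend to zero uniformly at infinity there. Suppose $\int|F(t+ib)|\,dt\le Q$ whenever $|b|<\sigma$. Then, for all real $t_0$ and all $\Delta>0$,
$$\Big|\Delta\sum_{j\in\mathbb Z}F(t_0+j\Delta)-\int_{\mathbb R}F\Big|\le\frac{2Q}{e^{2\pi\sigma/\Delta}-1}.$$

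### 2.2 Point Games

All functions on $[0,\infty)$ or $[0,\infty)^2$ in this subsection have finite support. We write $[x]$ and $[x,y]$ for unit point masses, $\|\cdot\|_1$ for the sum of absolute values, and $g^{\mathsf T}(x,y)=g(y,x)$.

**Definition 2.1.** A real function $\ell$ on $[0,\infty)$ is *valid* if $\sum_x\ell(x)=0$ and
$$\sum_x\ell(x)\frac{x}{x+\lambda}=-\lambda\sum_x\frac{\ell(x)}{x+\lambda}\ge0\quad\text{for all }\lambda>0.$$
A function $g$ on $[0,\infty)^2$ is *horizontal* if every row $g(\cdot,y)$ is valid, and *vertical* if $g^{\mathsf T}$ is horizontal. A *point game* with $n$ moves and *value* $c$ is a sequence of probability distributions
$$p_0=\tfrac12[1,0]+\tfrac12[0,1],\quad p_1,\ \dots,\quad p_n=[c,c]$$
in which each difference $p_k-p_{k-1}$ is horizontal or vertical.

Valid functions form a convex cone. The function $x/(x+\lambda)$ is increasing and concave in $x$, and it is decreasing and convex in $1/x$. Jensen's inequality therefore gives three kinds of valid function, where $p$ is a probability distribution:

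- a *raise* $[x']-[x]$, for $x'\ge x$;
- a *merge* $[x]-p$, for $x\ge\sum_u u\,p(u)$;
- a *split* $p-[x]$, for $p$ supported on $(0,\infty)$ with $\sum_u p(u)/u\le1/x$.

The next result is due to Kitaev and Mochon; see Mochon (2007), Aharonov et al. (2016) and Miller (2020). We use it only for the lower bound.

**Fact 3 (Protocols Give Point Games).** If a protocol with $n\ge1$ messages has bias at most $\varepsilon$, then for every $c>\frac12+\varepsilon$ there is a point game of value $c$ with at most $Cn$ moves.

Semidefinite duality supplies a Loewner-monotone sequence of PSD certificates for each party. The distribution $p_k$ is their joint spectral law in the honest state, read backward in time. The moves are valid because $\mathbf Z\mapsto-(\mathbf Z+\lambda\mathbf I)^{-1}$ is operator monotone.

### 2.3 Bounds on the Number of Rounds

Mochon (2007) constructed a family of "ladders" whose biases approach $1/(4k+2)$, for $k=1,2,\dots$. Aharonov et al. (2016) simplified his proof and showed that $(1/\varepsilon)^{O(1/\varepsilon)}$ messages and $O(\log(1/\varepsilon))$ qubits suffice. Arora, Roland and Vlachou (2021) gave explicit unitaries for these games.

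In the other direction, Ambainis (2004) proved $n(\varepsilon)=\Omega(\log\log(1/\varepsilon))$. Miller (2020) improved this to $\exp(\Omega(1/\sqrt\varepsilon))$. He showed that a low bias forces a rational function attached to the game to concentrate, and that a concentrated rational function must be large. Section 5 follows this strategy, with different potentials and a sharp concentration estimate.

The kernel in Section 4.2 is Bohman's (1960), and the extremal problem behind it goes back to Boas and Kac (1945).

## 3 From PSD Supermartingales to Protocols

We first state a variant of the incremental construction of Wang and Ramdas in which a fixed matrix sits in the middle of the product.

**Lemma 3.1 (Two-Sided Products).** Let $\mathbf Z\succeq0$, and let $\{\mathbf K_k\}$ be bounded adapted matrices with $\mathbb E(\mathbf K_k^*\mathbf Z\mathbf K_k\mid\mathcal F_{k-1})\preceq\mathbf Z$. Then
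$$\mathbf Y_k=\mathbf K_1^*\cdots\mathbf K_k^*\,\mathbf Z\,\mathbf K_k\cdots\mathbf K_1,\qquad\mathbf Y_0=\mathbf Z,$$
is a PSD supermartingale.

*Proof.* Conjugate the hypothesis by the $\mathcal F_{k-1}$-measurable matrix $\mathbf K_{k-1}\cdots\mathbf K_1$. ∎

This gives a short proof of Mochon's converse to Fact 3, which we include because it also controls the registers.

**Theorem 3.2 (Point Games Give Protocols).** Suppose a point game has value $c$ and $n$ moves, and all its coordinates lie in a finite set $\mathcal X$. For every $\delta>0$ there is a protocol with at most $n$ messages, registers of dimension at most $|\mathcal X|^2$, and cheating probabilities at most $c+\delta$.

*Proof.* Alice holds $\mathsf A=\mathbb C^{\mathcal X}$, Bob holds $\mathsf B=\mathbb C^{\mathcal X}$, and they pass $\mathsf M=\mathbb C^{\mathcal X\times\mathcal X}$ between them. Put $\mathbf D=\operatorname{diag}(x+\delta)_{x\in\mathcal X}$ and
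$$\psi_k=\sum_{x,y}\sqrt{p_k(x,y)}\ |x\rangle_{\mathsf A}|x,y\rangle_{\mathsf M}|y\rangle_{\mathsf B}.$$
The parties start in the product state $\psi_n$ and run the game backward.

Suppose $p_k-p_{k-1}$ is horizontal. For each $y$, validity at the parameters $\lambda+\delta$ lets us apply Fact 1 with $w=\sqrt{p_k(\cdot,y)}$ and $u=\sqrt{p_{k-1}(\cdot,y)}$. Call the resulting matrix $\mathbf T_y$. Define $\mathbf T$ on $\mathsf A\otimes\mathsf M$ to act as $\mathbf T_y$ on $\operatorname{span}\{|x\rangle|x,y\rangle:x\in\mathcal X\}$, for each $y$, and as zero on the orthogonal complement of these subspaces. The subspaces are mutually orthogonal and invariant under $\mathbf Z=\mathbf D\otimes\mathbf I$. Hence
$$\mathbf T\psi_k=\psi_{k-1},\qquad\mathbf T^*\mathbf T\preceq\mathbf I,\qquad\mathbf T^*\mathbf Z\mathbf T\preceq\mathbf Z.$$

Alice performs the measurement with Kraus operators $\mathbf T$ and $(\mathbf I-\mathbf T^*\mathbf T)^{1/2}$. On the second outcome she stops and claims victory. Bob treats vertical moves in the same way. At the end, each party measures their own register and concedes on reading $1$. Honest parties never stop early and reach $\psi_0$, so exactly one concedes, each with probability $1/2$.

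Now let Bob be dishonest. Before Alice's $k$-th measurement he applies a channel to $\mathsf M$ and his workspace, with Kraus operators $\mathbf W_1,\dots,\mathbf W_m$. Draw $i$ uniformly, independently at each step, and put $\mathbf K_k=\sqrt m\,\mathbf T\mathbf W_i$. Since $\mathbf Z$ acts only on $\mathsf A$,
$$\mathbb E\,\mathbf K_k^*\mathbf Z\mathbf K_k\preceq\sum_i\mathbf W_i^*\mathbf Z\mathbf W_i=\mathbf Z.$$
Thus Lemma 3.1 applies. Let $\phi$ be the initial state, which has $|c\rangle$ in $\mathsf A$, and let $r$ be the number of Alice's measurements. The projection $\mathbf\Pi=|1\rangle\langle1|\otimes\mathbf I$ satisfies $\mathbf\Pi\preceq\mathbf Z$. So Alice concedes with probability
$$\mathbb E\|\mathbf\Pi\mathbf K_r\cdots\mathbf K_1\phi\|^2\le\mathbb E\langle\phi,\mathbf Y_r\phi\rangle\le\langle\phi,\mathbf Z\phi\rangle=c+\delta.$$
The case of a dishonest Alice is symmetric. ∎

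## 4 The Upper Bound

### 4.1 Ladders from Nonnegative Kernels

As in Mochon's construction, we look for a horizontal function that is antisymmetric away from the axes, so that it cancels against its transpose. Given $\omega>0$ and a finitely supported real sequence with $a_{-m}=-a_m$, define its *kernel*
$$\kappa(t)=\sum_m a_m\tanh\frac{t-m\omega}2=-\sum_m a_m\frac{\sinh m\omega}{\cosh t+\cosh m\omega}.\tag2$$
The second form comes from pairing $m$ with $-m$, and it shows that $\kappa$ is even. Given $0<c<\Gamma$, define points $x_j\in(c,\Gamma)$, for $j\in\mathbb Z$, by
$$\xi_j=\tanh\frac{j\omega}2,\qquad\frac1{x_j}=\frac{1-\xi_j}{2c}+\frac{1+\xi_j}{2\Gamma}.\tag3$$

**Lemma 4.1 (Ladder Rows).** If $\kappa\ge0$ on $\mathbb R$, then for every $j$ the function
$$\ell_j=\sum_i(1-\xi_i)\,a_{i-j}\,[x_i]-\kappa(j\omega)\,[0]$$
is valid.

*Proof.* Let $\zeta=\tanh(\theta/2)\in[0,1)$. The subtraction formula for $\tanh$ gives
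$$\frac{1-\xi_i}{1-\zeta\xi_i}=\frac1{1+\zeta}\Big(1-\tanh\frac{i\omega-\theta}2\Big).$$
Since the sequence $a$ is odd and sums to zero,
$$\sum_i\frac{(1-\xi_i)\,a_{i-j}}{1-\zeta\xi_i}=\frac{\kappa(j\omega-\theta)}{1+\zeta}\ge0.\tag4$$
At $\zeta=0$, this says that $\ell_j$ has total mass zero.

For $\lambda>0$, put $B=1+\frac\lambda2(\frac1c+\frac1\Gamma)$ and $\zeta=\frac\lambda{2B}(\frac1c-\frac1\Gamma)\in(0,1)$. By (3), $x_i/(x_i+\lambda)=B^{-1}(1-\zeta\xi_i)^{-1}$. The point $0$ contributes nothing to $\sum_x\ell_j(x)\,x/(x+\lambda)$, so this sum is $B^{-1}$ times (4). ∎

### 4.2 A Concentrated Kernel

We will see that the bias is about half the mean of $\xi_j^2$ under the weights $\kappa(j\omega)$. The number of messages is $\|a\|_1$ up to polynomial factors. The next lemma trades one against the other.

**Lemma 4.2 (Discretized Bohman Kernel).** Let $L$ be a large integer, $\omega=1/L$ and $J=6L^2$. There is an odd sequence $a$, supported on $|m|\le L^2$, such that $\|a\|_1\le Ce^{\pi L}$, $\ \kappa\ge0$, $\ \kappa(0)\ge1$, and
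$$v:=\frac{\sum_{|j|\le J}\xi_j^2\,\kappa(j\omega)}{\sum_{|j|\le J}\kappa(j\omega)}\le(1+o(1))\frac{\pi^2}{4L^2}.$$

*Proof.* Define
$$K(x)=\Big(\frac{\cos(x/2)}{1-x^2/\pi^2}\Big)^2,\qquad f(t)=K(Lt)e^{-t^2},\qquad A(s)=\frac{f(s+i\pi)-f(s-i\pi)}{4\pi i}.$$
These functions are entire and real on $\mathbb R$. The function $A$ is odd, and $|K(z)|\le Ce^{|\operatorname{Im}z|}$. Hence
$$|A(s+ib)|\le Ce^{(\pi+|b|)L-s^2}\quad\text{for real }s\text{ and }|b|\le1.\tag5$$

Fix a real $t$ and integrate $\frac12f(z)\coth\frac{z-t}2$ around the strip $|\operatorname{Im}z|\le\pi$. The only pole is at $z=t$, so
$$f(t)=\int_{\mathbb R}A(s)\tanh\frac{t-s}2\,ds=-\int_{\mathbb R}A(s)\frac{\sinh s}{\cosh t+\cosh s}\,ds.$$

For $|\operatorname{Im}s|\le1$ we have $\operatorname{Re}\cosh s>0$, and thus $|\cosh t+\cosh s|\ge\cosh t$. Apply Fact 2 to the last integral with $\sigma=1$ and $\Delta=\omega$. By (5), the error is at most $Ce^{(\pi+1)L-2\pi L}/\cosh t$. Dropping the nodes with $|s|>L$ costs at most $Ce^{(\pi+1)L-L^2}/\cosh t$. So the kernel of the sequence $\omega A(m\omega)\mathbb 1_{\{|m|\le L^2\}}$ is within $Ce^{-2L}/\cosh t$ of $f$.

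Now subtract $e^{-L}$ from the term $m=1$ and add it to the term $m=-1$, and call the new sequence $a$. By (2), this raises the kernel by $2e^{-L}\sinh\omega/(\cosh t+\cosh\omega)$, which exceeds the error when $L$ is large. Therefore
$$0\le f\le\kappa\le f+e^{-L}.$$
In particular $\kappa(0)\ge1$, and (5) gives $\|a\|_1\le Ce^{\pi L}$.

The denominator of $v$ tends to $\sum_jK(j)$ as $L\to\infty$. Since $|\xi_j|\le|j|/(2L)$, the numerator is at most $(4L^2)^{-1}\sum_jj^2K(j)+13L^2e^{-L}$. It remains to show that $\sum_jj^2K(j)=\pi^2\sum_jK(j)$.

The function $G(x)=(x^2-\pi^2)K(x)$ is entire of exponential type $1$ and is $O(x^{-2})$ on $\mathbb R$. Its Fourier transform is therefore continuous and vanishes outside $(-1,1)$. Also, $G$ vanishes at every odd multiple of $\pi$. Poisson summation with steps $1$ and $2\pi$ gives
$$\sum_jG(j)=\int_{\mathbb R}G=2\pi\sum_jG\big((2j+1)\pi\big)=0.\qquad∎$$

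### 4.3 Assembling the Game

Truncating the ladder leaves a signed remainder at each end, and the negative entries of the ladder must be supplied with mass. Two lemmas deal with this; both are proved in Section 7. The second is a version of the catalyst argument of Mochon (2007) and Aharonov et al. (2016) that tolerates a small error.

**Lemma 4.3 (Collapsing a Cluster).** Let $0<\delta\le c$, and let $\mathcal X_0\subset[c,c+\eta]$ be a set of $r$ points containing $c$. Let $b$ be a real function on $\mathcal X_0^2$ with total mass $m\ge\frac12$ and $20r\eta\|b\|_1\le\delta$. Then $m[c+\delta,c+\delta]-b$ is the sum of a horizontal and a vertical function. Their coordinates lie in $\mathcal X_0\cup\{c+\delta\}$, and their norms add to at most $7\|b\|_1$.

**Lemma 4.4 (Catalysis).** Let $\Gamma\ge2$, $\ 0<\delta\le\frac12$ and $\beta=\delta^2/(24\Gamma^2)$. Let $\mathcal X\subset\{0\}\cup[\frac12,\Gamma]$ be finite and contain $1$ and $c>0$. Suppose a horizontal $h$ and a vertical $h'$, both supported on $\mathcal X^2\setminus\{(0,0)\}$, satisfy
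$$p_0+h+h'=[c,c]+b,\qquad\|b\|_1\le\beta.$$
Then there is a point game of value $c+\delta$ with at most $C(1+\|h\|_1/\beta)$ moves and $|\mathcal X|+C$ coordinates.

**Proposition 4.5.** For every large integer $L$ there is a point game of value at most $\frac12+(1+o(1))\frac{\pi^2}{8L^2}$, with at most $CL^{14}e^{\pi L}$ moves and $CL^2$ coordinates.

*Proof.* Take $a,\kappa,J,v$ from Lemma 4.2, and set
$$\Gamma=L^3,\qquad\delta=L^{-3},\qquad c=\frac{1+v}2+\frac1\Gamma,\qquad\gamma=\Big(2\sum_{|j|\le J}\kappa(j\omega)\Big)^{-1}\le\frac12.$$
Define $g(\cdot,x_j)=\gamma(1-\xi_j)\ell_j$ for $|j|\le J$, and let all other rows vanish. By Lemma 4.1, $g$ is horizontal. Moreover $\|g\|_1\le CL^2e^{\pi L}$.

*The axes.* We have $g(0,x_j)=-w_j$, where $w_j=\gamma(1-\xi_j)\kappa(j\omega)\ge0$. Since $\kappa$ is even, $\sum_jw_j=\frac12$ and $\sum_jw_j\xi_j=-\frac v2$. By (3),
$$2\sum_j\frac{w_j}{x_j}=\frac{1+v}{2c}+\frac{1-v}{2\Gamma}=1-\frac1{c\Gamma}+\frac{1-v}{2\Gamma}\le1.$$
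Thus $s=\sum_jw_j[x_j,0]-\frac12[1,0]$ is a horizontal split. Put $h_0=g+s$. In $p_0+h_0+h_0^{\mathsf T}$, all mass on the axes cancels.

*The interior.* For $|j|\le J$ we have $g(x_i,x_j)=\gamma(1-\xi_i)(1-\xi_j)a_{i-j}$, an antisymmetric expression. So $g+g^{\mathsf T}$ vanishes at $(x_i,x_j)$ unless $|i-j|\le L^2$ and exactly one of $|i|,|j|$ exceeds $J$. Consequently
$$p_0+h_0+h_0^{\mathsf T}=b_-+b_+,$$
where $b_-$ involves only indices in $[-7L^2,-5L^2]$ and $b_+$ only indices in $[5L^2,7L^2]$.

*The two ends.* For $j\ge5L^2$ we have $1-\xi_j\le2e^{-5L}$. Hence $\|b_+\|_1\le CL^2e^{(\pi-10)L}\le e^{-L}$, and the total mass $m$ of $b_-$ satisfies $|m-1|\le e^{-L}$.

For $j\le-5L^2$, (3) gives $x_j\le c+2e^{-5L}$. Also $\|b_-\|_1\le CL^2e^{\pi L}$. Since $\pi<5$, Lemma 4.3 applies to $b_-$ with $\eta=2e^{-5L}$ and $r\le CL^2$.

Adding the functions from that lemma to $h_0$ and $h_0^{\mathsf T}$, we obtain a horizontal $h$ and a vertical $h'$ with
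$$p_0+h+h'=[c+\delta,c+\delta]+b,\qquad\|b\|_1\le2e^{-L},\qquad\|h\|_1\le CL^2e^{\pi L}.$$
Lemma 4.4 applies with $\beta=L^{-12}/24$. It gives a game of value $c+2\delta=\frac12+\frac v2+3L^{-3}$, with the stated numbers of moves and coordinates. ∎

**Theorem 4.6 (Upper Bound).** As $\varepsilon\downarrow0$, there are protocols with bias at most $\varepsilon$ that use $\exp\big((\pi^2/\sqrt8+o(1))/\sqrt\varepsilon\big)$ messages and registers of $O(\log(1/\varepsilon))$ qubits.

*Proof.* Fix $\eta>0$ and take $L=\lceil(1+\eta)\pi/\sqrt{8\varepsilon}\rceil$. For small $\varepsilon$, the game of Proposition 4.5 has value strictly below $\frac12+\varepsilon$. Theorem 3.2 turns it into a protocol with at most $CL^{14}e^{\pi L}$ messages and registers of dimension at most $CL^4$. Now let $\eta\downarrow0$. ∎

## 5 The Lower Bound

### 5.1 The Drift of the Resolvent

Let $\varepsilon<\frac14$, and take a protocol with $n=n(\varepsilon)$ messages and bias at most $\varepsilon$. Fact 3 gives a point game of value $\frac12+\frac\varepsilon{1-2\varepsilon}$. Apply the map $x\mapsto\varepsilon+(1-2\varepsilon)x$, which preserves validity, to both coordinates. All coordinates are now positive, and the game runs from $\frac12[1-\varepsilon,\varepsilon]+\frac12[\varepsilon,1-\varepsilon]$ to $[c,c]$, where $c=\frac12+\varepsilon$.

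Let $g$ be the sum of all horizontal moves and of the transposes of all vertical moves. Then $g$ is horizontal and $\|g\|_1\le Cn$. For every symmetric function $\Omega$, the moves telescope:
$$\sum_{x,y}g(x,y)\,\Omega(x,y)=\Omega(c,c)-\Omega(1-\varepsilon,\varepsilon).\tag6$$

Define
$$H(\lambda,y)=-\sum_x\frac{g(x,y)}{x+\lambda}\ge0.$$
This is the total drift of the certificates' resolvents, sorted by the other party's eigenvalue $y$. It plays the role of the compensator in a Doob decomposition. For real $\theta$, put
$$\mu_\theta(y)=\frac{H(ye^{-\theta},y)}{1+e^\theta},\qquad z_y(\theta)=y(1-e^{-\theta})-1.$$

**Lemma 5.1 (Concentration of the Drift).** For every real $\theta$,
$$\sum_yz_y(\theta)^2\mu_\theta(y)\le2\varepsilon.\tag7$$
For each fixed $\theta>0$, as $\varepsilon\downarrow0$,
$$\sum_y\mu_\theta(y)=\tanh^2(\theta/2)+O(\varepsilon).\tag8$$

*Proof.* Consider the symmetric function
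$$\chi(x,y)=\frac{x+y}{x^2+y^2+2xy\cosh\theta}=\sum_\pm\frac1{1+e^{\pm\theta}}\cdot\frac1{x+ye^{\mp\theta}}.$$
The two weights $1/(1+e^{\pm\theta})$ add to $1$, and $x+y-1=(x+ye^{\mp\theta})+z_y(\pm\theta)$. Hence the symmetric potential $\Omega=x+y-(x+y-1)^2\chi$ can be written as
$$\Omega(x,y)=\varphi(y)-\sum_\pm\frac{z_y(\pm\theta)^2}{1+e^{\pm\theta}}\cdot\frac1{x+ye^{\mp\theta}}$$
for some function $\varphi$. The rows of $g$ sum to zero, so $\varphi$ drops out of (6), and
$$\sum_\pm\sum_yz_y(\pm\theta)^2\mu_{\pm\theta}(y)=2\varepsilon-4\varepsilon^2\chi(c,c)\le2\varepsilon.$$
All terms on the left are nonnegative, which proves (7).

Applying (6) to $-\chi$ gives
$$\sum_y\big(\mu_\theta(y)+\mu_{-\theta}(y)\big)=\chi(1-\varepsilon,\varepsilon)-\chi(c,c)=1-\frac1{\cosh^2(\theta/2)}+O(\varepsilon).$$
For $\theta>0$ we have $z_y(-\theta)\le-1$, so (7) gives $\sum_y\mu_{-\theta}(y)\le2\varepsilon$. This proves (8). ∎

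### 5.2 The Cost of Concentration

Lemma 5.1 confines the drift in each row to a window of width about $\sqrt\varepsilon$. Analyticity makes this expensive.

**Theorem 5.2 (Lower Bound).** $\displaystyle\liminf_{\varepsilon\downarrow0}\sqrt\varepsilon\,\log n(\varepsilon)\ge\pi^2/\sqrt8$.

*Proof.* Fix $\eta\in(0,1)$, $\ \sigma\in(0,\pi)$ and a small $\alpha>0$. In this proof, constants may depend on these three numbers. Put $L=(1-\eta)\pi/\sqrt{8\varepsilon}$ and $I=[\alpha,\alpha+\alpha^2]$.

For $y>1$, the function $z_y$ vanishes at $\theta_y=\log\frac y{y-1}$, and
$$z_y(\theta)=\frac{1-e^{\theta_y-\theta}}{e^{\theta_y}-1}.$$
Let $\mathcal Y$ be the set of rows $y>1$ with $\theta_y\in I$. If $y\in\mathcal Y$ and $|\theta-\theta_y|\ge\pi/L$, then
$$|z_y(\theta)|\ge z_*:=\frac{1-e^{-\pi/L}}{e^{\alpha+\alpha^2}-1}.$$

For $y\in\mathcal Y$, define $W_y(\theta)=\exp(-(\theta-\theta_y)^2/\alpha^6)$ and
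$$F_y(\theta)=\big(z_y(\theta)^2-z_*^2\big)\,\mu_\theta(y)\,W_y(\theta).$$
Then $F_y\ge0$ at all the nodes $\theta_y+(2j+1)\pi/L$, $\ j\in\mathbb Z$.

The function $\theta\mapsto\mu_\theta(y)$ is analytic for $|\operatorname{Im}\theta|<\pi$. For $|\operatorname{Im}\theta|\le\sigma$ and $x>0$,
$$|x+ye^{-\theta}|\ge ye^{-\operatorname{Re}\theta}/C,\qquad|1+e^\theta|\ge e^{\operatorname{Re}\theta}/C.$$
So $|\mu_\theta(y)|\le C\|g(\cdot,y)\|_1$ on that strip. The set $\mathcal Y$ lies in a fixed bounded interval, and $W_y$ decays like a Gaussian. Fact 2 with $\Delta=2\pi/L$ therefore gives $\int F_y\ge-C\|g(\cdot,y)\|_1e^{-\sigma L}$. Summing over $\mathcal Y$,
$$Cn\,e^{-\sigma L}\ \ge\ z_*^2\int\sum_{y\in\mathcal Y}\mu_\theta(y)W_y(\theta)\,d\theta\ -\int\sum_{y\in\mathcal Y}z_y(\theta)^2\mu_\theta(y)W_y(\theta)\,d\theta.\tag9$$

By (7), the second integral is at most
$$2\varepsilon\int\sup_{y\in\mathcal Y}W_y(\theta)\,d\theta\le2\varepsilon(\alpha^2+\sqrt\pi\,\alpha^3).$$

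For the first integral, fix $\theta$ in the interior of $I$. By (7), the rows with $|z_y(\theta)|>\varepsilon^{1/4}$ have $\mu_\theta$-mass at most $2\sqrt\varepsilon$. On the remaining rows, $y=(1+z_y(\theta))/(1-e^{-\theta})$, so $\theta_y\to\theta$ uniformly as $\varepsilon\downarrow0$. These rows eventually lie in $\mathcal Y$, and $W_y(\theta)\to1$ on them. By (8), the integrand tends to $\tanh^2(\theta/2)$. Fatou's lemma shows that the first integral has lower limit at least $\alpha^2\tanh^2(\alpha/2)$.

Finally, $z_*^2\sim8\varepsilon(1-\eta)^{-2}(e^{\alpha+\alpha^2}-1)^{-2}$. Dividing (9) by $2\varepsilon\alpha^2$ gives
$$\liminf_{\varepsilon\downarrow0}\frac{Cn\,e^{-\sigma L}}{2\varepsilon\alpha^2}\ge\frac{4\tanh^2(\alpha/2)}{(1-\eta)^2(e^{\alpha+\alpha^2}-1)^2}-1-\sqrt\pi\,\alpha.$$
As $\alpha\downarrow0$, the right side tends to $(1-\eta)^{-2}-1>0$. Fix $\alpha$ so that it is positive. Then $\log n\ge\sigma L-O(\log(1/\varepsilon))$. Letting $\sigma\uparrow\pi$ and $\eta\downarrow0$ finishes the proof. ∎

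Theorems 4.6 and 5.2 together give (1).

## 6 Remarks and Extensions

### 6.1 Comparison with Mochon's Ladders

In Proposition 4.5 the bias is essentially $v/2$. For the kernel $\cosh^{-2k}(t/2)$, the continuous analogue of $v$ is
$$\frac{\int_{-1}^1\xi^2(1-\xi^2)^{k-1}\,d\xi}{\int_{-1}^1(1-\xi^2)^{k-1}\,d\xi}=\frac1{2k+1}.$$
Half of this is Mochon's bias $1/(4k+2)$. That kernel has no real zeros, and its variance is of order $1/k$. Our kernel oscillates, which reduces the variance to order $1/L^2$ with coefficients that are still only exponential in $L$.

### 6.2 Where the Constant Comes From

The lower bound is tight because the two proofs use the same nodes. Bohman's kernel vanishes at every odd multiple of $\pi/L$ except $\pm\pi/L$, and Theorem 5.2 tests the drift at exactly these offsets. This gives the variance $\pi^2/L^2$, and hence the bias $\pi^2/(8L^2)$.

The cost $e^{\pi L}$ reflects the Loewner order. The resolvent $(x+\lambda)^{-1}$ is singular only for negative $\lambda$, which lies at distance $\pi$ from the real axis in the variable $\log\lambda$.

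### 6.3 Strong Coin Flipping

In strong coin flipping, neither party may push the coin toward either outcome. Chailloux and Kerenidis (2009) reach the optimal cheating probability $1/\sqrt2$, up to an additive $O(\varepsilon)$, with $O(\log(1/\varepsilon))$ sequential runs of a weak protocol of bias $\varepsilon$. By Theorem 4.6, their reduction needs only $\exp(O(1/\sqrt\varepsilon))$ messages. We make no claim that this is optimal for the strong problem.

## 7 Omitted Proofs

### 7.1 Proof of Lemma 4.3

Let $\ell$ be supported in $[c,c+\eta]$ with total mass $m'$, and suppose $2\eta\|\ell\|_1\le m'\delta$. Then $m'[c+\delta]-\ell$ is valid, because $\delta\le c$ gives
$$\sum_x\frac{\ell(x)}{x+\lambda}-\frac{m'}{c+\delta+\lambda}\ge\frac{m'\delta}{2(c+\lambda)^2}-\frac{\eta\|\ell\|_1}{(c+\lambda)^2}\ge0.$$

Write $b=b_1+b_2$, where $b_2$ is supported on the row $y=c$ and
$$b_2(x,c)=\sum_yb(x,y)-\frac m{2r}\quad\text{for }x\in\mathcal X_0.$$
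Each column of $b_1$ has mass $m/(2r)\ge1/(4r)$, and $b_2$ has mass $m/2$. Also $\|b_1\|_1\le\frac52\|b\|_1$ and $\|b_2\|_1\le\frac32\|b\|_1$. The hypothesis therefore lets us apply the first paragraph to each column of $b_1$ and to the row $b_2$.

Move each column of $b_1$ vertically to height $c+\delta$, and move $b_2$ horizontally to $(c+\delta,c)$. The resulting masses are positive. Since $\eta\le\delta$, one raise takes each of them to $(c+\delta,c+\delta)$. The norms of all these functions add to at most $4\|b\|_1+3m\le7\|b\|_1$. ∎

### 7.2 Proof of Lemma 4.4

Let $N=\max\{1,\lceil\|h\|_1/\beta\rceil\}$. The function $|b|+|h|/N$ has mass at most $2\beta$ and is supported on $\mathcal X^2\setminus\{(0,0)\}$.

*Preparing the catalyst.* Set aside $12\beta p_0$. On each axis, apply the split $\frac13[\frac12]+\frac23[2]-[1]$ to this portion. This puts mass $2\beta$ at each of $(\frac12,0)$ and $(0,\frac12)$. Every point of $\mathcal X^2\setminus\{(0,0)\}$ can be reached from one of these two by a horizontal and a vertical raise. So in a bounded number of moves we reach
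$$(1-12\beta)p_0+q,\qquad q\ge|b|+|h|/N,$$
where $q$ has mass $12\beta$ and is supported in $[0,\Gamma]^2$.

*Running the moves.* Alternate the moves $(1-12\beta)h/N$ and $(1-12\beta)h'/N$. After $k\le N$ pairs, the distribution is
$$q+(1-12\beta)\Big(\big(1-\tfrac kN\big)p_0+\tfrac kN\big([c,c]+b\big)\Big)\ge|h|/N.$$
It therefore stays nonnegative at the half-steps as well. Since $b$ has total mass zero, we end at $(1-12\beta)[c,c]+q'$, where $q'\ge0$ has mass $12\beta$.

*Absorbing the catalyst.* Raise $q'$ to $(\Gamma,\Gamma)$, and raise mass $\delta/(2\Gamma)$ from $(c,c)$ to $(c,\Gamma)$. The mean of the row $y=\Gamma$ is then at most $c+24\beta\Gamma^2/\delta=c+\delta$. Merge that row to $(c+\delta,\Gamma)$, and raise the remaining mass to $(c+\delta,c)$.

All the mass now lies in one column, whose mean is at most $c+\delta/2+12\beta\Gamma\le c+\delta$. A final merge gives $[c+\delta,c+\delta]$. We used $2N+O(1)$ moves and $O(1)$ new coordinates. ∎

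## 8 Conclusion

We have determined the leading asymptotics of $\log n(\varepsilon)$ for quantum weak coin flipping. Equivalently, the least bias achievable with $n$ messages is $(1+o(1))\,\pi^4/(8\log^2n)$. Both directions rest on the drift of a certificate that decreases in the Loewner order. We have not determined the lower-order terms of $\log n(\varepsilon)$, or the number of gates needed to implement the contractions of Theorem 3.2.
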